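\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{corB}{Corollary B}
\theoremstyle{definition}
\newtheorem{rem}{Remark}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sG}{\mathcal{G}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sU}{\mathcal{U}}
\newcommand{\sY}{\mathcal{Y}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\var}{\mathrm{var}}
\DeclareMathOperator{\CC}{CC}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sw}{Sw}
\DeclareMathOperator{\Tr}{Tr}
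\DeclareMathOperator{\Fib}{Fib}
\DeclareMathOperator{\supp}{supp}

\title{Absolute characteristic cycles in étale cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct the characteristic cycle of a constructible étale sheaf on a regular scheme of mixed characteristic, in every rank and dimension, and show that it computes the Artin conductor of the cohomology.
The cycle is extracted from the failure of absolute Poincaré duality on hypersurfaces.
\end{abstract}

\maketitle

\setlength{\parindent}{0em}
\parskip 0.6em

Fix an algebraically closed field $k$ of characteristic $p>0$ and a prime $\ell\ne p$.
The model for this paper is the following theorem.

\begin{thm}[Beilinson, Saito]
Let $X$ be a smooth $k$-scheme of dimension $d$.
Every constructible $\mathbf F_\ell$-sheaf $\sF$ on $X$ has a characteristic cycle $\CC(\sF)$, a conic $d$-cycle on $T^*X$ which is additive in $\sF$, étale local, and supported on the singular support.
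If $X$ is projective, then $\chi(X,\sF)$ is the intersection number of $\CC(\sF)$ with the zero section.
\end{thm}

See \cite{Bei,Sai17}.
The multiplicities are characterized by the Milnor formula for morphisms from $X$ to curves.
They can also be obtained by specializing along the diagonal of $X\times X$, as in \cite{KS,SXY}.

Now let $S=\Spec\sO_K$, where $\sO_K$ is a complete discrete valuation ring of characteristic zero with residue field $k$ and uniformizer $\pi$.
Our aim is an absolute form of this theorem, for a regular quasi-projective $S$-scheme $X$ of dimension $d$.
Neither method applies: $X$ has too few morphisms to curves, and the diagonal of $X\times_SX$ misses the arithmetic direction.

Saito has defined a substitute for the cotangent bundle along the special fibre \cite{Sai22a,Sai22b}.
This \emph{Frobenius--Witt cotangent bundle} $FT^*X$ is a vector bundle of rank $d$ on $X_k$, whose fibre at a closed point $x$ is the Frobenius twist of $\m_x/\m_x^2$.
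We write $\mathbb T^*X$ for the disjoint union of $FT^*X$ and $T^*X_K$.
A \emph{cycle on $\mathbb T^*X$} is a $\Q$-linear combination of
\begin{itemize}
\item irreducible conic Lagrangians in $T^*X_K$, called \emph{horizontal}, and
\item irreducible conic closed subsets of dimension $d$ in $FT^*X$, called \emph{vertical}.
\end{itemize}
For $X$ projective over $S$, a cycle $C$ has an intersection number $(C,d\pi)$.
If $C$ is vertical, this is the degree of its intersection with the zero section of $FT^*X$; the horizontal case is in \S\ref{s:cot}.
The Artin conductor of an $\ell$-adic complex $\sG$ on $S$ is
\[ a(\sG)=\dim\sG_{\bar K}-\dim\sG_k+\Sw(\sG_{\bar K}). \]

\begin{thmA}
Let $X$ be a regular quasi-projective $S$-scheme.
Every constructible étale sheaf $\sF$ of $\Q$-vector spaces on $X$ has a canonical cycle $\CC(\sF)$ on $\mathbb T^*X$ with the following properties.
\begin{enumerate}
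\item[(i)] \emph{Additivity and locality.}
$\CC$ is additive in short exact sequences and commutes with étale pull-back.
\item[(ii)] \emph{Closed immersions.}
If $i:X\to X'$ is a closed immersion of regular schemes, then $\CC(i_*\sF)=i_!\CC(\sF)$, where $i_!$ denotes inverse image under $\mathbb T^*X'|_X\to\mathbb T^*X$.
\item[(iii)] \emph{Support.}
If $\sF\otimes\Q_\ell$ is micro-supported on $C\subseteq FT^*X$ in the sense of \cite{Sai22b}, then the vertical part of $\CC(\sF)$ is supported on $C$.
\item[(iv)] \emph{The two fibres.}
The horizontal part of $\CC(\sF)$ is minus the classical characteristic cycle of $\sF|_{X_K}$.\footnote{We use the signs of \cite{Sai17}: the constant sheaf on a smooth $n$-fold has cycle $(-1)^n$ times the zero section.}
If $X$ is smooth over $k$, so that $FT^*X$ is the Frobenius pull-back of $T^*X$, then the push-forward of $\CC(\sF)$ to $T^*X$ is the Beilinson--Saito cycle of $\sF\otimes\Q_\ell$.
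\item[(v)] \emph{Conductor formula.}
If $g:X\to S$ is projective, then
\[ -a(g_*\sF\otimes\Q_\ell)=(\CC(\sF),d\pi). \]
\end{enumerate}
\end{thmA}

\begin{corB}
Let $\Lambda$ be a finite extension of $\mathbf F_\ell$ or of $\Q_\ell$.
The construction extends to all constructible complexes of $\Lambda$-modules, with properties \textup{(i), (ii), (iv)} and \textup{(v)}.
In particular, let $X$ be regular, flat and projective over $S$, let $j:X_K\to X$ be the inclusion, and let $\sF$ be a local system of rank $n$ on $X_K$.
Then $C=\CC(j_!\sF)-n\CC(j_!\Lambda)$ is a cycle on $FT^*X$, and
\[ \Sw R\Gamma(X_{\bar K},\sF)-n\Sw R\Gamma(X_{\bar K},\Lambda)=-(C,\text{\upshape zero section}). \]
\end{corB}

\begin{rem}
The existence of singular supports in $FT^*X$, with the bound $d$ on their dimension, was recently proven in \cite{SS}.
A cycle with a conductor formula was constructed by Ooe for sheaves of rank one on arithmetic surfaces \cite{Ooe}, and the problem in general rank is raised in the introduction of \cite{Sai23}.
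Conductor formulas in terms of classes of zero-cycles go back to Bloch \cite{Blo}, Abbes \cite{Abb} and Kato--Saito \cite{KS04,KS13}; see also \cite{BP}.
To our knowledge Theorem~A is new already in rank two on arithmetic surfaces.
\end{rem}

\begin{rem}
Absolute Poincaré duality \cite{Kha} says that the Gysin morphism of a morphism between regular schemes is invertible on the constant sheaf.
On other sheaves it has a cone, which we use to localize an intersection product.
The main point is that the resulting pairing is a \emph{trace} (Proposition~\ref{p:trace}).
Several ideas are borrowed.
That an intersection product on a hypersurface is independent of the ambient regular scheme is the principle behind Hochster's theta pairing \cite{Hoc} and the localized product of \cite{KS04}.
The passage from complete intersections to hypersurfaces is the Cayley trick, as in \cite{Orl}, and our localization is akin to that of Kiem--Li \cite{KL}.
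The use of the Radon transform is Beilinson's \cite{Bei}.
The comparison over $k$ follows the plan of \cite{SXY}.
\end{rem}

\section{The absolute cotangent bundle}\label{s:cot}

Schemes are quasi-projective over $S$, apart from some localizations and completions.
Dimensions are normalized so that $\Spec K$ has dimension $1$; thus Lagrangians in $T^*X_K$ have dimension $d$.
Functors are derived, and Chow groups have rational coefficients.

To obtain rational multiplicities we work in the stable $\infty$-category $\D(X)$ of constructible Beilinson motives \cite{CD19}.
It has the six operations, duality, continuity, regular base change, Gysin morphisms \cite{DJK} and absolute purity.
It is invariant under universal homeomorphisms, and over a field all its objects are dualizable.
Constructible $\Q$-sheaves define objects of $\D(X)$, and the $\ell$-adic realization commutes with the six operations \cite{CD16}.
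We write $\{n\}$ for $(n)[2n]$ and $\omega$ for the dualizing object, normalized so that $\CH_n(X)=H^0(X,\omega\{-n\})$.

For a function $u$ on a regular scheme, $du$ denotes the usual differential on the generic fibre and the Frobenius--Witt differential on the special fibre.
We use the following facts from \cite{Sai22a,Sai22b}.
Elements of $\m_x$ are independent in $\m_x/\m_x^2$ if and only if their differentials at $x$ are independent, and $d(uv)=u^p\,dv$ at a zero of $v$ in the special fibre.
The usual exact sequences for smooth morphisms and for regular closed subschemes hold, with the relative cotangent and conormal bundles twisted by Frobenius on the special fibre.

Let $Y\to X$ be a projective morphism of regular schemes, and embed $Y$ in a smooth $X$-scheme $M$.
The \emph{conormal cone} $N^*_{Y/X}$ is the kernel of the map from the conormal bundle of $Y\subseteq M$ to $T^*(M/X)$.
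It depends only on the cotangent complex of $Y/X$, so it is functorial in $Y$.
Taking differentials gives a map
\[ \rho:N^*_{Y/X}\to\mathbb T^*X. \]
On each reduced fibre over $S$ this is a proper morphism, homogeneous of degree $1$ over $K$ and of degree $p$ over $k$.
It is injective on the fibres over $Y$.
Hence so are the maps $N^*_{Y/X}\times_YY'\to N^*_{Y'/X}$ for $Y'\to Y$ with $Y'$ regular.

Let $C\subseteq T^*X_K$ be an irreducible isotropic cone not contained in the zero section.
A \emph{model} of $C$ is a regular integral $Y$ projective over $X$, an alteration $Y_K\to\bP(C)$, and a line subbundle $L\subseteq N^*_{Y/X}$ extending the tautological line.
Models exist.
Indeed, take $Y$ without $L$ by \cite{dJ}.
Isotropy gives a section $Y_K\to\bP(N^*_{Y/X})$, and we replace $Y$ by a regular alteration of its closure.

\begin{lem}\label{l:hor}
Let $N=N^*_{Y/X}$ and let $N^h$ be the closure of $N_K$.
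Then $\rho(N_K)$ is isotropic, and $\dim\rho(N^h_k)\le d-1$.
\end{lem}
\begin{proof}
The Liouville form vanishes on $N_K$, hence on its image, as $K$ has characteristic zero.
Choose models $(Y_C,L_C)$ for the components $C$ of $\rho(N_K)$ not contained in the zero section.
Then $\dim Y_C\le d-1$, so $\dim (L_C)_k\le d-1$.
A closed point of $\bP(N^h)_k$ is the specialization of a point with values in a trait $S'$ finite over $S$.
After enlarging $S'$, its image in some $\bP(C)$ lifts to an $S'$-point of $Y_C$.
We obtain two line subbundles of $N^*_{S'/X}$ which agree generically, hence agree.
So $\rho(N^h_k)$ lies in the union of the $\rho((L_C)_k)$ and of the zero section over the image of $N^h_k$.
\end{proof}

Call a closed cone $W\subseteq N$ \emph{small} if $\dim\rho(W_k)\le d$.
For such $W$ we define a map $\rho_*$ from $\CH_d(W)$ to cycles on $\mathbb T^*X$.
The horizontal part is obtained by restricting to $W_K$ and pushing forward.
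For the vertical part, restrict to $W_k\smallsetminus\rho^{-1}\rho(N^h_k)$, which is open in $W$, push forward, and multiply by $p^{-d}$.
The images have dimension $\le d$, and the set removed from $FT^*X$ has dimension $<d$, so we get actual cycles.

Suppose that $X$ is projective, and fix an embedding in $P=\bP^n_S$ with $n\ge d$.
We put $(C,d\pi)=(i_!C,d\pi)$, which is consistent with the definition given for vertical cycles.
Let $\theta:N^*_{Y/P}\to\Omega_{P/S}$ be the natural map.
If $C\subseteq T^*P_K$ is a conic Lagrangian other than the zero section, with a model $(Y,L)$, then $\theta$ is a section of $\Omega_{P/S}\otimes L^{-1}$ on $Y$ vanishing only on $Y_k$.
Using the localized top Chern class, set
\[ (C,d\pi)=\deg\big(c_n(\Omega_{P/S}\otimes L^{-1},\theta)\cap[Y]\big)\big/\deg(Y_K/\bP(C)). \]
Any two models are dominated by a third, so this is well defined.

\begin{lem}\label{l:int}
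Let $Y\to P$ be projective with $Y$ regular, and let $A\subseteq N^*_{Y/P}$ be an irreducible cone of dimension $n+1$ not contained in the zero section.
Then $(\rho_*[A],d\pi)=\deg\big(c_n(\Omega_{P/S}(1),\theta)\cap[\bP(A)]\big)$, where $\sO(1)$ is tautological on $\bP(A)$.
\end{lem}
\begin{proof}
If $A$ is flat over $S$, take a regular alteration of $\bP(A)$ dominating a model of $\rho(A_K)$.
On it $\sO(-1)$ and $L$ agree, and we apply the projection formula.
Suppose $A$ lies over $k$.
The bundle $FT^*P$ is an extension of $F^*\Omega_{P_k}$ by the trivial line spanned by $d\pi$.
So the intersection of a cone with its zero section is the degree of $c_n(F^*\Omega_{P_k}\otimes\sO(1))$ on the projectivization.
This class pulls back under $\rho$ to $p^nc_n(\Omega_{P/S}(1))$, and $\rho$ has degree $p$ on each line.
The factor $p^{n+1}$ cancels the normalization of $\rho_*$.
\end{proof}

\section{The defect of Poincaré duality}

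Let $h$ be a function on a scheme $P$, with zero locus $\iota:H\to P$ and open complement $j$.
Using the Kummer class $\kappa(h)$, define for $\sA\in\D(P)$
\[ \Phi_h(\sA)=\Fib\big(\iota^*\sA\oplus\iota^*\sA(-1)[-1]\xrightarrow{(1,\kappa(h))}\iota^*j_*j^*\sA\big), \]
and let $\var:\Phi_h(\sA)\to\iota^*\sA$ be the first projection.
The boundary of $\kappa(h)$ is the Gysin class, so there is an exact triangle
\[ \iota^*\sA\{-1\}\xrightarrow{\mathrm{gys}}\iota^!\sA\to\Phi_h(\sA), \]
and $\var$ extends the natural map $\iota^!\sA\to\iota^*\sA$.
These constructions commute with smooth pull-back and proper push-forward.
For any $e:P'\to P$ there is a compatible base change map $e^*\Phi_h(\sA)\to\Phi_{he}(e^*\sA)$.
By purity, $\Phi_h(\sA)$ vanishes if $H$ is a regular divisor in a regular scheme and $\sA$ is dualizable.
It also vanishes if $H$ is a smooth divisor in a smooth $X$-scheme and $\sA$ comes from $X$.

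A \emph{localized class} of dimension $n$ on a scheme $\Sigma$ is a diagram $\Q\to\Delta\to\omega_\Sigma\{-n\}$ in $\D(\Sigma)$.
Localized classes have smooth pull-backs and proper push-forwards.
If $\Delta$ is supported on a closed subset $W$, the diagram comes from $W$ and defines an element of $\CH_n(W)$.

A class $\alpha\in H^0_H(P,\sA)$ and a morphism $\beta:\iota^*\sA\to\omega_H\{-n\}$ give the localized class
\begin{equation}\label{e:loc}
\Q\xrightarrow{\ \alpha\ }\Phi_h(\sA)\xrightarrow{\beta\circ\var}\omega_H\{-n\}.
\end{equation}
If $\alpha$ comes from a class with support in $H_1\subseteq H$, then
\begin{equation}\label{e:naive}
\text{\eqref{e:loc} agrees with $\beta(\alpha)$ in }\CH_n(H_1\cup\supp\Phi_h(\sA)),
\end{equation}
as one sees by taking sections of $\iota^!\sA\to\Phi_h(\sA)\to\iota^*\sA$ with support in $H_1$.

Let $R$ be regular with a strict normal crossings divisor $D$.
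Its \emph{strata} are $R$ and the intersections of components of $D$.
Let $\sU(R,D)$ be the thick subcategory generated by Tate twists of the constant sheaves on the strata.
It is stable under $\sA\mapsto\sA^\vee=\mathcal{H}om(\sA,\Q)$.
A closed subscheme is \emph{transversal} if it meets each stratum in a regular subscheme of one fixed codimension.
Purity then holds for it with coefficients in $\sU(R,D)$.

\begin{lem}[Change of ambient scheme]\label{l:amb}
Let $\sA\in\sU(R,D)$.
Let $h,h'$ be sections of line bundles $L,L'$ whose zero schemes $H,H'$ are transversal divisors, and put $Z=H\cap H'$.
Let $\alpha\in H^0_Z(R,\sA\{1\})$ and $\beta:\sA|_Z\to\omega_Z\{-n\}$.
View $\alpha$ as a class on $H'$ by purity, and let $c$ be the localized class \eqref{e:loc} for the function $\xi h$ on $(L^\vee\smallsetminus0)|_{H'}$.
Define $c'$ symmetrically.

Let $\Sigma\subseteq (L^\vee\oplus L'^\vee)|_Z\smallsetminus0$ be the closed set where $\xi h+\xi'h'$ has vanishing differential on some stratum.
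Its projections to $(L^\vee\smallsetminus 0)|_Z$ and $(L'^\vee\smallsetminus 0)|_Z$ are finite and radicial, and their images support $c$ and $c'$.
On $\Sigma$ we have $c\simeq c'$.
\end{lem}
\begin{proof}
The differentials $dh$ and $dh'$ are nonzero on every stratum.
So at a point of $Z$ there is at most one relation between them up to scalars, the one on the deepest stratum, and it involves both.
This and purity give the assertions about the projections.
Identify $Z_0=\bP(\Sigma)$ with its image in $Z$ by universal homeomorphism.
Put $N=(L\oplus L')|_Z$.
Over $Z_0$, the annihilator of $\Sigma$ is a line subbundle $\Theta\subseteq N$ complementary to both summands.

Consider the deformation to the normal bundle
\[ \mathcal R=\{(h,h')=t(v,v')\}\subseteq (L\oplus L')\times\A^1, \]
whose locus $t=0$ is $N$.
By the Jacobian criterion, $\mathcal R$ is transversal of codimension $2$ at every point of $U=N\smallsetminus\Theta$.
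Hence on $U$ the $!$-restriction of $\sA$ from $\mathcal R$ is the pull-back of $\iota_Z^!\sA\{1\}$.
So $\alpha$ and $\beta$ define a localized class $c_U$ for the function $t$.
It is supported over $Z_0$, and its middle term is an extension of objects pulled back from $Z$.
The map
\[ U|_{Z_0}\to (N/\Theta)\smallsetminus0\simeq\Sigma \]
is an $\A^1$-bundle, so by homotopy invariance $c_U$ is pulled back from $\Sigma$.

The loci $v'=0$ and $v=0$ are two sections of this bundle.
Where $v'=0$ and $v\ne0$, the scheme $\mathcal R$ is $(L^\vee\smallsetminus0)|_{H'}$, with $\xi=v^{-1}$ and $t=\xi h$.
Gysin morphisms are compatible with transverse base change.
Therefore the base change map $\Phi_t\to\Phi_{\xi h}$ is invertible and identifies the restriction of $c_U$ with $c$.
The other section gives $c'$.
\end{proof}

We also need the Cayley trick.
Let $s$ be a section of a bundle $E$ of rank $r\ge1$ on a regular scheme $M$, with regular zero scheme $Y$ of codimension $r$.
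The divisor $H=\{\xi(s)=0\}$ in the bundle of lines $\bP(E^\vee)$ is regular.
For $q:H\to M$ we have
\begin{equation}\label{e:cayley}
q_*\Q\simeq\Q_Y\{1-r\}\oplus\bigoplus_{i=0}^{r-2}\Q\{-i\}.
\end{equation}
Indeed, let $u:\Q_Y\{1-r\}\to q_*\Q$ be pull-back to $\bP(E^\vee)|_Y$ followed by push-forward to $H$.
Let $u':q_*\Q\to\Q_Y\{1-r\}$ be restriction to $\bP(E^\vee)|_Y$ followed by integration.
By proper base change, the powers of $c_1(\sO(1))$ identify the last sum with the fibre of $u'$.
Moreover
\begin{equation}\label{e:sign}
u'u=(-1)^{r-1},
\end{equation}
because the normal bundle of $\bP(E^\vee)|_Y$ in $H$ restricts to $\Omega(1)$ on each $\bP^{r-1}$.

\section{Supports}

Let $X$ be regular of dimension $d$, let $P$ be smooth over $X$, and let $H=\{h=0\}\subseteq P$ be a regular divisor.
At a point $x\in H_k$ where $H$ is not smooth over $X$, the nonzero covector $dh$ comes from $FT^*X$.
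It defines a point $\xi(x)\in\bP(FT^*X)$.
By the dimension of a point we mean that of its closure.

\begin{prop}\label{p:supp}
If $\dim\xi(x)\ge d$, then $x^*\Phi_h(\sG)=0$ for every $\sG\in\D(X)$.
\end{prop}

For torsion coefficients a bound of this kind is proven in \cite{SS}.
We need it for motives, so we give a proof.
The following lemma replaces translation by a vector field.

\begin{lem}\label{l:transl}
Let $R$ be regular, and let $u_1,\dots,u_n,t$ be functions vanishing at a point $z$ of residue characteristic $p$, with $t\in\m_z^2$.
On $\{u=tw\}\subseteq R\times\A^n$, let $j$ be the inclusion of $\{t\ne0\}$, and let $\Psi$ be the restriction of $j_*\Q$ to $\bar z\times\A^n$.
Let $\lambda$ be a linear form on $\bar z\times\A^n$ with $\sum\lambda_i^p\,du_i\ne0$.
Then $\lambda_!\Psi$ is constant on $\A^1$, that is, pulled back from $\bar z$.
\end{lem}
\begin{proof}
Put $Z=\{u=t=0\}$.
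Let $\tilde R\subseteq R\times\bP^n$ be the locus where $(u,t)$ is proportional to $(w:w_\infty)$.
It contains $Z\times\bP^n$, with complement $R\smallsetminus Z$.
The direct image of $\Q$ from this complement extends $\Psi$ to $\bP^n$.

Let $\mathcal H\subseteq R\times\bP^{n\vee}$ be the universal hypersurface of $(u,t)$.
By smooth and proper base change, the family of the $R\Gamma(\Pi,\Psi)$, for hyperplanes $\Pi$, is the restriction to $\bar z\times\bP^{n\vee}$ of the direct image of $\Q$ from $\mathcal H\smallsetminus(Z\times\bP^{n\vee})$.
Where $\mathcal H$ is a regular divisor, purity shows that this is an extension of $\Q$ and a shifted twist of the pull-back of $\omega_Z$.
This holds along the line of hyperplanes $\lambda(w)=\mu w_\infty$, $\mu\in\A^1$, so the family is constant there.
These hyperplanes all have the same intersection with $w_\infty=0$, and removing it gives the claim.
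\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:supp}]
\emph{Step 1: reduction to a trait.}
Suppose that $X$ is cut out in a regular scheme $X'$ by a regular sequence $g_1,\dots,g_c$.
Locally we can lift $P$ and $h$ to $X'$.
Replace $P$ by $P\times\A^c$, the function $h$ by $h+\sum\lambda_ig_i$, and $x$ by the generic point of $x\times\A^c$.
This pulls back $\Phi_h(\sG)$ along $\A^c$, and replaces $\xi(x)$ by the generic point of its preimage in $\bP(FT^*X')$.
The hypothesis is preserved.

We may thus assume $X=\bP^n_S$.
Then $\xi(x)$ is not on the section $d\pi$, and the closure $Z$ of its image in $\bP(T^*\bP^n_k)$ has dimension $\ge n$.
We claim that every cubic form $f$ has $f=0$ and $df\in\sO(-1)$ at some point of $Z$.
These conditions define a section of a bundle of rank $n$, an extension of $\sO_{\bP^n}(3)$ by $\mathcal Q\otimes\sO_{\bP^n}(1)$.
Here $\mathcal Q=(\Omega/\sO(-1))\otimes\sO_{\bP^n}(2)$ is globally generated.
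The top Chern class is $3\sum_{b=1}^n\eta^bc_{n-b}(\mathcal Q)$, where $\eta$ is the hyperplane class of $\bP^n$.
On an $n$-dimensional subvariety of $Z$ every term is nonnegative.
The term for which $b$ is the dimension of the image in $\bP^n$ is positive.
This proves the claim.

Apply the first paragraph again to the cubic Veronese embedding $X\subseteq\bP=\bP^e_S$.
Now $\xi(x)\in\bP(FT^*\bP)$ has dimension $\ge e+1$.
By the claim, its relative part is conormal to a hyperplane $y$ which is the generic point of $\bP^\vee_k$.

Let $Q\subseteq\bP\times\bP^\vee$ be the incidence scheme.
By \eqref{e:cayley} for the diagonal of $\bP\times\bP$, the motive $\sG$ is a retract of the Radon transform along $Q$ of some $\sG'\in\D(\bP^\vee)$.
By proper base change it suffices to show that $\Phi_h(\sG')$ vanishes at the points over $x$ of the smooth $\bP^\vee$-scheme $P\times_{\bP}Q$.
The regular divisor $H\times_{\bP}Q$ is smooth over $\bP^\vee$ at all these points except $(x,y)$.
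Its covector $\xi'\in\bP(FT^*\bP^\vee)$ at $(x,y)$ differs from $\xi(x)$ by a multiple of the differential of the equation of $Q$.
This relation is symmetric, so $\xi'$ determines $\xi(x)$ and $\dim\xi'\ge e+1$.
Hence $\xi'$ is transcendental over $k(y)$.

Localize $\bP^\vee$ at $y$, strictly henselize and complete.
We are reduced to the following case: $X=\Spec\sO$ is a complete trait with uniformizer $\pi$ and separably closed residue field $k_1$, and $\xi(x)$ is transcendental over $k_1$.

\emph{Step 2: tame coefficients.}
Since $\xi(x)\ne d\pi$, the special fibre of $H$ is a regular divisor in that of $P$ at $x$.
So $x^*\Phi_h(\sG)=0$ if $\sG$ is supported at the closed point, where it is dualizable.
The same holds for $\sG=g_*\Q$ when $g:Y\to X$ is a tame extension of traits, because $H\times_XY$ is then regular over $x$.

\emph{Step 3: wild extensions.}
Let $g:Y\to X$ be a Galois extension of traits with group $\Gamma$ and largest nonlogarithmic ramification break $r>1$.
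Embed $Y$ in a smooth $X$-scheme $M$, with a regular sequence of equations $s_1,\dots,s_c$.
Let $\sO''/\sO$ be a large Galois extension with group $\Gamma''$, and let $a\in\sO''$ have valuation $r$.
Let $\sY$ be the normalization of $\{s=aw\}\subseteq M_{\sO''}\times\A^c$.
We use the following results of Abbes--Saito and Saito \cite{AS}, \cite[Introduction and \S\S3--4]{Sai23}.
\begin{itemize}
\item For any finite extension and any radius $r$, the geometric components of the special fibre of this normalization are the orbits of the $r$-th ramification group on the geometric generic fibre of the extension.
\item At the largest break, $\sY$ is smooth along its special fibre, which is finite étale over $\A^c$. The fibre over $0$ is the geometric generic fibre of $Y$.
\item Each component is a $\Gamma^r$-torsor over $\A^c$, and $\Gamma^r$ is an $\mathbf F_p$-vector space. Each nontrivial character $\chi$ of $\Gamma^r$ gives the Artin--Schreier sheaf $\sL_\chi$ of a nonzero linear form $\lambda_\chi$ defined over $\bar k_1$.
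\end{itemize}

Let $A$ be the stalk at $\bar x$ of the direct image of $\Q$ from the generic fibre of $H\times_XY$.
Define $A''$ likewise for $\sO''$.
We claim that $\Gamma^r$ acts trivially on $A$.

Choose $m\ge1$ with $mr\in\mathbf Z$.
We apply Lemma~\ref{l:transl} to
\[ R=H\times_XM\times\A^1_v,\qquad u=(s,\,v^m-\pi),\qquad t=v^{mr}, \]
at the common zero over $x$, with $\lambda=(\lambda_\chi,0)$.
The hypothesis holds.
Otherwise $\sum\lambda_i^p\,ds_i$ would be a nonzero covector of $X$, algebraic over $k_1$ and killed on $H$, hence proportional to $\xi(x)$.

On $\{u=tw\}$ and near $t=0$, the function $\pi$ is a unit times $v^m$.
So over $\sO''$ the normalization of $\{u=tw\}$ is, near its special fibre, $H\times\sY\times\sY_2$.
Here $\sY_2$ is the normalization of $\{v^m-\pi=aw_0\}$.
The preimage of a closed disc under a polynomial is a disjoint union of closed discs.
Hence $\sY_2$ is smooth along its special fibre, which is a disjoint union of affine lines.
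On each line the unit $t/a$ is constant.
By smooth base change,
\[ \Psi=(A''\otimes q_*\Q)^{\Gamma''}, \]
where $q$ is the map from the special fibre of $\sY\times\sY_2$ to $\A^{c+1}$.

Choose a component $\sY^\circ\times\A^1$ of that fibre.
By the first result recalled above, its stabilizer in $\Gamma''$ has image $\Gamma^r$ in $\Gamma$.
The stabilizer acts on $\sY^\circ$ over $\A^c$, and the fibre over $0$ shows that it acts through $\Gamma^r$ as the full group of deck transformations.
Extend the coefficients to $\Q(\zeta_p)$ and integrate over the last coordinate.
Since $A$ is a summand of $A''$, the result has the direct summand $A_\chi\otimes\sL_\chi\{-1\}$, up to rescaling $\A^c$.
Here $A_\chi$ is the part of $A$ of character $\chi^{-1}$.
By Lemma~\ref{l:transl}, $A_\chi\otimes\sL_\psi$ is constant on $\A^1$, where $\sL_\psi$ is a nontrivial Artin--Schreier sheaf.
Tensoring with $\sL_\psi^{-1}$ and taking $R\Gamma_c$ gives $A_\chi=0$.
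This proves the claim.

By Step 2 we may replace $g_*\Q$ by the direct image of its generic fibre.
By purity on the generic fibre, $\bar x^*\Phi_h(g_*\Q)$ is then a twist of the cone of the base change map $\Q\oplus\Q(-1)[-1]\to A$.
So $\Gamma^r$ acts trivially on it, and it is unchanged when $Y$ is replaced by $Y/\Gamma^r$.
By induction and Step 2, it vanishes.

\emph{Step 4: general coefficients.}
By \cite[Thm.~6.5]{dJ}, $\D(X)$ is generated by objects supported at the closed point and by twists of direct images of $\Q$ from projective strictly semistable schemes over finite extensions $Y$ of $X$.
Such a scheme is locally smooth over $Y_n=\{x_1\cdots x_n=\pi_Y\}$.
It suffices to show that $\Phi_h(\Q)$ vanishes on $P\times_XY_n$ at all points over $x$.

Step 3 is the case $n=1$.
The blow-up of $Y_n\times\A^1_v$ along $x_n=v=0$ has the two charts $Y_{n+1}$ and $Y_n\times\A^1$.
By induction, over $x$ the object $\Phi_h(\Q)$ is supported on the complement of the second chart.
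This complement maps isomorphically onto its image, so it suffices to show that the push-forward vanishes.
That follows from the blow-up formula, induction, and Step 2 applied to the centre, which is an affine space over the closed point of $Y$.
\end{proof}

\section{The construction}\label{s:con}

A \emph{test datum} $T=(B,D,Y,\sL)$ over $X$ consists of:
\begin{itemize}
\item a smooth $S$-scheme $B$ of relative dimension $b$, with a relative strict normal crossings divisor $D$;
\item a transversal closed subscheme $Y\subseteq X\times B$ of codimension $r\ge1$, such that $f:Y\to X$ is projective;
\item an object $\sL\in\sU(B,D)$.
\end{itemize}
We put $\sF_T=f_*(\sL|_Y)$.
Replacing $\sL$ by $\sL^\vee\{\dim Y-d\}$ gives a test datum $T^\vee$ with $\sF_{T^\vee}=\sF_T^\vee$.

Let $N^*$ be the conormal bundle of $Y$ in $X\times B$.
Let $N(T)\subseteq N^*$ be the union of the cones $N^*_{Y_I/X}$ over the strata $Y_I$ of $Y$.
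The maps $\rho$ glue to $N(T)$: in local coordinates on $B$ adapted to $D$, they are all induced by the projection to $\mathbb T^*X$.
So $\rho_*$ is defined for small cones in $N(T)$.

A \emph{chart} for $T$ is a smooth morphism $M\to X\times B$ with a section $s$ of a bundle $E$ of rank $r$ on $M$.
We require that the zero scheme of $s$ be $\tilde Y=M\times_{X\times B}Y$, and that $\tilde Y\to Y$ be an affine bundle.
Then $E^\vee|_{\tilde Y}$ is an affine bundle over $N^*$.
To construct a chart, take a Jouanolou device of $X\times B$.
Extend the normal bundle of the affine scheme $\tilde Y$ to a bundle $E$ on an affine étale neighbourhood $M$.
Lift its identity to a section $s$ vanishing on $\tilde Y$, and shrink $M$.

Let $\sG\in\D(X)$, and let $\alpha:\sF_T\to\sG$ and $\beta:\sG\to\sF_T$ be morphisms.
On $X\times B$ put $\sA=\sL^\vee\boxtimes\sG$.
This equals $\mathcal{H}om(\sL,\sG)$, as one checks on generators.
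By adjunction $\alpha$ is a class in $H^0_Y(X\times B,\sA\{b\})$, and $\beta$ gives a morphism $\sA|_Y\to\Q_Y$.
Pull both back to $E^\vee$ and form the localized class \eqref{e:loc} for the function $h=\xi(s)$.

The object $\Phi_h(\sA)$ vanishes wherever $h$ defines a smooth divisor over $X$ on each stratum.
So it is supported over $N(T)$.
Away from the zero section, $h$ defines a regular divisor on each stratum.
By continuity, the stalks at the generic points of the support of a motive are nonzero.
Proposition~\ref{p:supp}, applied on the special fibre of each stratum, therefore shows that $\Phi_h(\sA)$ is supported over a small cone $W\subseteq N(T)$.
By homotopy invariance we obtain
\[ c(\alpha,\beta)\in H^0_W(N^*,\Q\{b\})=\CH_d(W), \]
and we define
\[ \langle\alpha,\beta\rangle_T=(-1)^r\rho_*c(\alpha,\beta). \]
This cycle on $\mathbb T^*X$ is unchanged when $W$ is enlarged.
For an endomorphism $\gamma$ of $\sF_T$ put $\tau_T(\gamma)=\langle\id,\gamma\rangle_T$.
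For now these depend on the chart.

\begin{lem}\label{l:formal}
\leavevmode
\begin{enumerate}
\item[(a)] $\langle\alpha,\beta\rangle_T=\tau_T(\beta\alpha)$.
\item[(b)] If $\sL$ and $\sG$ have finite filtrations and $\alpha,\beta$ are filtered morphisms, then $\langle\alpha,\beta\rangle$ is the sum of the pairings of their graded pieces.
\item[(c)] Let $i:X\to X'$ be a closed immersion of regular schemes, cut out by a regular sequence $g_1,\dots,g_c$.
Suppose that $(M,E\oplus\sO^c,(s,g))$ is a chart over $X'$, and use $(M,E,s)|_X$ over $X$.
Then $\tau_T(i_*\gamma)=(-1)^ci_!\tau_T(\gamma)$.
\item[(d)] Let $g:X=\bP^n\times X'\to X'$ be the projection.
Suppose that $T$ is also a test datum over $X'$, and that $Y\to\bP^n$ factors through $B$.
Let $\theta:N^*\to\Omega_{\bP^n/S}$ be the natural map.
For suitable charts, $c(g_*\alpha,g_*\beta)$ is the restriction of $c(\alpha,\beta)$ to $\{\theta=0\}$.
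The equality holds with supports in $W'\cup(W\cap\{\theta=0\})$, where $W'$ is the cone used for $g_*\sG$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) This is the naturality of $\Phi_h$ and $\var$ in $\sG$.

(b) The class $\alpha$ lifts to $\mathrm{Fil}^0\sA$.
The morphism $\sA|_Y\to\Q$ is filtered, with target in degree zero, so on $\mathrm{Fil}^0\sA$ it factors through $\mathrm{gr}^0\sA=\bigoplus_i(\mathrm{gr}^i\sL)^\vee\boxtimes\mathrm{gr}^i\sG$.
Apply naturality to $\sA\leftarrow\mathrm{Fil}^0\sA\to\mathrm{gr}^0\sA$.

(c) On the support of $i_*\sG$ the function $\xi(s)+\sum\lambda_ig_i$ equals $\xi(s)$.
So the localized class over $X'$ is the pull-back along $\A^c$ of the one over $X$.
On the special fibre $\rho$ has degree $p^c$ in the variables $\lambda_i$, which is absorbed by the normalization.

(d) Let $(M',E',s')$ be a chart over $X'$.
Take $M=\bP^n\times M'$, and add to $s'$ the tautological section of $\sO(1)\boxtimes T_{\bP^n}(-1)$ that cuts out the graph of $M'\to\bP^n$.
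On $\tilde Y$ the new dual coordinate is $\pm\theta$, and where it vanishes $h$ restricts to $h'=\xi(s')$.
Base change and push-forward along $\bP^n$ give
\[ g_*\big(\Phi_h(\sL^\vee\boxtimes\sG)|_{\theta=0}\big)\to\Phi_{h'}(\sL^\vee\boxtimes g_*\sG). \]
This map takes $\alpha$ to $g_*\alpha$, and $\beta\circ\var$ factors through it as $g_*\beta\circ\var$.
\end{proof}

Charts as in (c) exist locally on $X'$, by the construction above.
For $X'=X\times\A^1$, every chart over $X$ arises in this way.

\begin{prop}\label{p:trace}
Let $T,T'$ be test data over $X$, with arbitrary charts.
For $\alpha:\sF_T\to\sF_{T'}$ and $\beta:\sF_{T'}\to\sF_T$ we have
\[ \tau_T(\beta\alpha)=\tau_{T'}(\alpha\beta). \]
In particular $\tau_T$ does not depend on the chart.
\end{prop}
\begin{proof}
Write $\gamma^t$ for the transpose of a morphism $\gamma$.
We will show that for $\alpha:\sF_T\to\sF_{T'}^\vee$ and $\beta:\sF_{T'}^\vee\to\sF_T$,
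\begin{equation}\label{e:sym}
\langle\alpha,\beta\rangle_T=\langle\alpha^t,\beta^t\rangle_{T'}.
\end{equation}
By Lemma~\ref{l:formal}(a) this says $\tau_T(\beta\alpha)=\tau_{T'}((\alpha\beta)^t)$.
The case $T'=T^\vee$, $\alpha=\id$ gives $\tau_T(\beta)=\tau_{T^\vee}(\beta^t)$, and the two identities together give the proposition.
By Lemma~\ref{l:formal}(c) for $X\subseteq X\times\A^1$, it suffices to prove \eqref{e:sym} away from the zero section.

Put $Z=Y\times_XY'$ and $\sA=\sL^\vee\boxtimes\sL'^\vee$; we suppress Tate twists.
The morphism $\alpha$ is a pairing $\sF_T\otimes\sF_{T'}\to\Q$, which by duality is a class in $H^0_Z(X\times B\times B',\sA)$.
The morphism $\beta$ is a pairing $\sF_T^\vee\otimes\sF_{T'}^\vee\to\Q$, that is, a morphism $\sA|_Z\to\omega_Z$.
The same data describe $\alpha^t$ and $\beta^t$.
By proper base change, the localized class defining $c(\alpha,\beta)$ is the push-forward of a localized class $c_1$ for the function $\xi(s)$ on $(E^\vee\smallsetminus0)\times_XY'$.
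Define $c_1'$ symmetrically.

On the regular scheme $R=\bP(E^\vee)\times_X\bP(E'^\vee)$, the sections $\xi(s)$ and $\xi'(s')$ define transversal divisors $H$ and $H'$.
Pull $\alpha$ and $\beta$ back to $\bP(E^\vee)|_{\tilde Y}\times_X\bP(E'^\vee)|_{\tilde Y'}$, and push them forward to $H\cap H'$.
Lemma~\ref{l:amb} gives isomorphic localized classes $c$ and $c'$.
They live on $\Sigma\times_Y\tilde Y\times_{Y'}\tilde Y'$, where
\[ \Sigma=\{(\xi,\xi')\in N(T)\times_XN(T'):\ \rho(\xi)=-\rho(\xi')\ne0\}. \]

Push $c$ forward to $(E^\vee\smallsetminus0)\times_XM'$ and apply \eqref{e:cayley} to $s'$.
The summands $\Q\{-i\}$ contribute nothing, since $\xi(s)$ defines a transversal divisor there.
So $u$ and $u'$ induce isomorphisms on $\Phi_{\xi(s)}$.
By construction, the class and the morphism defining $c$ are obtained from those defining $c_1$ by composing with $u$ and $u'$.
By \eqref{e:sign}, $c$ is therefore $(-1)^{r'-1}$ times the pull-back of $c_1$ along $\tilde Y'\to Y'$.
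Likewise $c'$ is $(-1)^{r-1}$ times the pull-back of $c_1'$.

Thus $(-1)^rc_1$ on $\Sigma\times_Y\tilde Y$ and $(-1)^{r'}c_1'$ on $\Sigma\times_{Y'}\tilde Y'$ become isomorphic on the product of these two affine bundles.
By smooth base change and homotopy invariance, both are pulled back from a single localized class $c_0$ on $\Sigma$.
Its push-forwards to $N(T)$ and $N(T')$ define the two sides of \eqref{e:sym}.

Finally push $c_0$ forward to $T^*X_K$, and to the complement in $FT^*X$ of $\rho(N(T)^h_k)\cup\rho(N(T')^h_k)$.
The preimage of this complement is open in $\Sigma$, and the set removed has dimension $<d$ by Lemma~\ref{l:hor}.
The resulting localized classes are supported in dimension $\le d$, so they define a cycle.
It can be computed through either $N(T)$ or $N(T')$.
The two maps to $\mathbb T^*X$ differ by $-1$, which fixes conic cycles.
\end{proof}

If a motive $\sG$ is the image of an idempotent $e$ on some $\sF_T$, we set
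\[ \CC(\sG)=(-1)^d\tau_T(e). \]
By Proposition~\ref{p:trace} this depends only on $\sG$.

For example, take $Y=X\times0\subseteq X\times\A^1_v$ and $\sL=\Q$, so that $h=\xi v$.
The Gysin class $[\xi=0]+[v=0]$ dies in $\Phi_h(\Q)$.
By \eqref{e:naive}, $c(\id,\id)$ is minus the zero section.
Hence
\begin{equation}\label{e:const}
\CC(\Q_X)=(-1)^d\rho_*[\text{zero section}].
\end{equation}

\begin{lem}\label{l:retract}
Let $X$ be connected.
For every finite diagram of constructible $\Q$-sheaves $\sF$ on $X$, there are $(B,D,Y)$ and a diagram of objects $\sL$ such that $\sF$ is a retract of $\sF_T$, compatibly with the diagram.
\end{lem}
\begin{proof}
On the absolute integral closure of $X$ the étale and Zariski topologies have the same sheaves.
There the diagram is pulled back from a finite poset, along a map defined by finitely many closed subsets with quasi-compact complements.
This descends to a finite cover of $X$.
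Blow up the closed subsets and apply \cite{dJ}.
We get a regular projective alteration $f:Y\to X$ on which they become unions of components of a strict normal crossings divisor $\bigcup D_i$.
So $f^*\sF$ is pulled back from the Boolean poset along $y\mapsto\{i:y\in D_i\}$.

Embed $Y$ in a product of projective spaces to which all the $\sO(D_i)$ extend.
Let $B$ be the total space of the sum of the extensions, and let $D$ be the union of the coordinate hyperplanes.
The canonical sections embed $Y$ transversally.
Let $\sL$ be the pull-back to $B$ of the sheaf on the poset; then $\sF_T=f_*f^*\sF$.
The trace $f_*\Q\to\Q$, divided by the degree, gives a natural retraction of $\sF\to f_*f^*\sF$.
\end{proof}

This completes the construction of $\CC(\sF)$.

\section{Traits}

In this section the coefficients are $\Q_\ell$.
Let $S_1$ be either $S$ or the completion of a smooth $k$-curve at a closed point.
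In the second case we work with $S_1$-schemes and use ordinary cotangent bundles over $k$.

Take $X=S_1$.
Every constructible complex $\sG$ is lisse at the generic point.
By purity, $\Phi_h(\sL^\vee\boxtimes\sG)$ is therefore supported on the special fibre, away from the zero section.
So Proposition~\ref{p:supp} is not needed, and \S\ref{s:con} applies to all $\ell$-adic objects and morphisms.
It defines the multiplicity $m_T(\gamma)\in\Q_\ell$ of the closed cotangent fibre in $\tau_T(\gamma)$, compatibly with realization and completion.

For an endomorphism $\gamma$ of $\sG$, put
\[ a(\gamma)=\Tr(\gamma\mid\sG_{\bar\eta})-\Tr(\gamma\mid\sG_k)+\sum_{\nu>0}\nu\Tr(\gamma\mid\sG_{\bar\eta}^{(\nu)}), \]
where $\sG_{\bar\eta}^{(\nu)}$ is the part of break $\nu$.
This is a trace, it is additive in filtrations, and $a(\id)=a(\sG)$.

\begin{prop}\label{p:trait}
We have $m_T(\gamma)=a(\gamma)$ for every endomorphism $\gamma$ of $\sF_T$.
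\end{prop}
\begin{proof}
By the monodromy theorem there is a Galois extension $g:S'\to S_1$, with group $\Gamma$, such that $g^*\sF_T$ has unipotent monodromy.
Embed $S'$ in $\A^1_{S_1}$ by a uniformizer $\pi'$; it is transversal to the divisor $0$.
Restriction from $\sU(\A^1_{S_1},0)$ to $S'$ is fully faithful, as one checks on the generators $\Q_\ell$ and $\Q_{\ell,0}$.
Its image consists of the complexes with unipotent monodromy.
Since $\sF_T$ is a retract of $g_*g^*\sF_T$, Proposition~\ref{p:trace} allows us to assume $T=(\A^1_{S_1},0,S',\sL)$.

We now use Lemma~\ref{l:formal}(b).
Every $\gamma$ respects truncation and the localization triangle of the closed point.
On a sheaf extended by zero it also respects the kernel of the logarithm of monodromy.
These filtrations come from $\sL$.
So we may assume that $\sL$ is a sum of copies of $\Q_{\ell,0}$ or of $j_!\Q_\ell$.
Endomorphisms of $g_*j_!\Q_\ell^n$ extend to $g_*\Q_\ell^n$.
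We are left with $\sL=\Q_{\ell,0}$, and with $\sL=\Q_\ell$ and $\gamma=\sigma\in\Gamma$.

In the first case $\sF_T$ is a skyscraper, and $m_T(\id)=-1=a(\id)$ by \eqref{e:const} and Lemma~\ref{l:formal}(c).

In the second case $a(\sigma)$ is the Artin character of $\Gamma$.
Use the chart $M=\A^1_{S_1}$, with $s$ the Eisenstein polynomial of $\pi'$.
By proper base change we may compute on the regular surface $\A^1_{S'}$.
There $\alpha$ is the class of the section $\pi'$, and $\beta$ is restriction to the section $\sigma^{\pm1}\pi'$.
For $\sigma\ne1$ these meet with multiplicity $i(\sigma)=v(\sigma\pi'-\pi')$.
By \eqref{e:naive}, $m_T(\sigma)=-i(\sigma)=a(\sigma)$.
Finally $\sum_\sigma\sigma$ factors through the constant sheaf on $S_1$.
Hence $\sum_\sigma m_T(\sigma)=0=\sum_\sigma a(\sigma)$ by Proposition~\ref{p:trace} and \eqref{e:const}, which settles $\sigma=1$.
\end{proof}

\section{Proofs of the asserted properties}

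\emph{Properties \textup{(i)} and \textup{(ii)}.}
Additivity follows from Lemma~\ref{l:retract}, applied to a short exact sequence, and Lemma~\ref{l:formal}(b).
Test data, charts and localized classes pull back along étale morphisms.
So (ii) is local on $X'$, and follows from Lemma~\ref{l:formal}(c).

\emph{Property \textup{(iii)}.}
The hypothesis means two things.
First, $C$ contains the zero section over $\supp\sF\cap X_k$.
Second, for $H\to X$ with $H$ regular, the Gysin morphism of $\sF\otimes\Q_\ell$ is invertible near each point of $H_k$ at which no nonzero element of $C$ is killed in $FT^*H$.
Compute $\CC(\sF)$ as $(-1)^d\langle\alpha,\beta\rangle_T$ with $\sG=\sF$.
Apply the hypothesis to the divisors $\xi(s)=0$ on the strata of $\bP(E^\vee)$.
It shows that, on the special fibre, the realization of $\Phi_h(\sA)$ is supported over $\rho^{-1}(C)$.
A $d$-cycle on a $d$-dimensional scheme is determined by its $\ell$-adic class, so (iii) follows.

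\emph{Property \textup{(v)}.}
Embed $X$ in $P=\bP^n_S$ with $n\ge d$.
In Lemma~\ref{l:retract} we may take $P$ as one of the factors of $B$, so that Lemma~\ref{l:formal}(d) applies to $P\to S$.
Away from the zero section, the class $c(\alpha,\beta)$ over $P$ is a combination of irreducible cones $A$, because $\CH_n(\bP(W))\to\CH_{n+1}(W\smallsetminus0)$ is surjective.
Each $A$ lies in some $N^*_{Y_I/P}$.

The restriction of $A\smallsetminus0$ to $\theta=0$ is the $\bG_m$-torsor over the zero-cycle $c_n(\Omega_{P/S}(1),\theta)\cap[\bP(A)]$.
Each $\bG_m$-orbit contributes $1$ to the multiplicity of the closed fibre of $\mathbb T^*S$.
The codimensions $r$ over $P$ and over $S$ differ by $n$, as do the dimensions of $P$ and $S$, so the signs cancel.
By Lemma~\ref{l:int} and (ii), the multiplicity of the closed fibre in $\CC(g_*\sF)$ is $(\CC(\sF),d\pi)$.
By Proposition~\ref{p:trait}, it is $-a(g_*\sF\otimes\Q_\ell)$.

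\emph{Property \textup{(iv)}, generic fibre.}
By (i) we may assume $X=X_K$.
By Artin's induction theorem, it suffices to treat $\sF=u_!\Q$ with $u:U\to X$ quasi-finite and $U$ smooth.
Choose a normal crossings compactification of $U$ over $X$.
By Lemma~\ref{l:formal}(b) we reduce to $f_*\Q$, where $f:Y\to X$ is projective and $Y$ is smooth.
Embed $Y$ in $\bP^n\times X$.
By \eqref{e:const} and Lemma~\ref{l:formal}(c),(d), $\CC(f_*\Q)$ is obtained from $(-1)^{\dim Y}$ times the conormal bundle of $Y$ by restricting to $\theta=0$ and pushing forward.
This is Kashiwara's formula for a proper direct image \cite[Ch.~IX]{KS}.
The extra sign comes from our normalization of dimension.

\emph{Property \textup{(iv)}, special fibre.}
Let $X$ be smooth over $k$.
Then $\rho$ factors through $T^*X$, and its composite with $FT^*X\to T^*X$ is the natural map followed by absolute Frobenius.
The latter multiplies $d$-cycles by $p^d$, so we are computing the ordinary push-forward to $T^*X$.
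By (i) and (ii) we may assume $X=\bP^d_k$.

Let $C$ be the singular support of the reduction of a lattice in $\sF\otimes\Q_\ell$.
Both cycles are supported on $C$, by (iii) and \cite[Prop.~8.13]{Sai17}.
They agree along the zero section, by \eqref{e:const} and (i).
Fix another component of $C$.
By \cite[Lem.~2.3]{SY} there is a pencil $f:X'\to\bP^1$, on a $C$-transversal blow-up of $X$, with the following properties.
Its characteristic points are isolated, lie outside the exceptional divisor, and lie in distinct fibres.
At one of them, $x$, the differential $df$ meets the given component and no other.

Apply Lemma~\ref{l:formal}(d) to the $\ell$-adic classes for $X'\subseteq X\times\bP^1$.
By the proof of (iii), we may take $W$ to lie over the singular support.
The multiplicity of $\CC(f_*(\sF|_{X'}))$ at $f(x)$ is thus the local intersection number $(\CC(\sF),df)_x$.
By Proposition~\ref{p:trait}, it is minus the total dimension of the vanishing cycles at $x$.
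This is the Milnor formula, which determines the multiplicity of the given component in Saito's cycle \cite[Thm.~5.9]{Sai17}.
Theorem~A is proven.

\emph{Corollary B.}
Reducing a lattice, we may assume that $\Lambda$ is finite.
On each stratum of a suitable stratification, a constructible sheaf $\sF$ is a representation of a finite group.
Send a group element to the average of the Galois conjugates of the Brauer trace of its $\ell$-regular part.
This is a rational combination of permutation characters, by Artin's theorem.
We obtain a class $[\sF]$ in the rationalized Grothendieck group of constructible $\Q$-sheaves.
It is additive, and compatible with pull-back and extension by zero.
Put $\CC(\sF)=\CC([\sF])$; then (i) and (ii) hold.

Elements of $p$-power order have fixed spaces of the same dimension on $\sF$ and on $[\sF]$.
So, after clearing denominators, $\sF$ and the reduction of $[\sF]$ modulo $\ell$ have the same wild ramification.
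This relation is preserved by direct images over $S$ \cite{Yat}, which gives (v).
It determines the characteristic cycle over a field \cite{SY}, which gives (iv).
In the last assertion of the corollary the horizontal parts cancel by (iv), and the Euler characteristics of the generic fibres cancel because $K$ has characteristic zero.

\section{Remarks}

The construction gives a cycle for every retract of a motive $\sF_T$, for instance for $f_*\Q$ with $f$ projective and with regular source.
Lemma~\ref{l:formal}(c),(d) then describe its behaviour under projective direct images.

Several questions remain.
We prove that the multiplicities are rational, but we do not bound their denominators.
We prove (iii) only for $\Q$-sheaves, since the class $[\sF]$ can have larger singular support than a torsion sheaf $\sF$.
We do not prove a formula for transversal pull-backs that are not étale, nor the local form of (v) at an isolated characteristic point.
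A pull-back formula should identify the multiplicities at the generic points of $X_k$ with those predicted by Saito's characteristic forms \cite{Sai23}.
It would also be the natural route to a comparison with Ooe's cycle, which we have not carried out.

\end{document}
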